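\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\mathcode`*="0203 % the star is an ordinary letter
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Keller's Conjecture in Dimension Seven by Hand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no Keller graph $G_{7,s}$ has a clique of size $128$. The cases
$s=3,4,6$ form the theorem with which Brakensiek, Heule, Mackey, and Narv\'aez
settled Keller's conjecture, using a SAT solver. Our proof is self-contained,
needs no computation, and treats all $s$ at once. One double count excludes a
configuration of five cubes. A second shows that, without this configuration,
a certain oriented graph on the seven coordinates would have too many arcs.
\end{abstract}

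\section{Introduction}

Keller's conjecture of 1930 states that whenever translates of the unit cube
tile $\mathbb R^n$, two of them have a whole facet in common~\cite{Ke}. Perron
confirmed it for $n\le6$~\cite{Pe}. It was refuted for $n\ge10$ by Lagarias and
Shor~\cite{LS}, and for $n\ge8$ by Mackey~\cite{Ma}.

Szab\'o~\cite{Sz} and Corr\'adi and Szab\'o~\cite{CS} turned the conjecture into
a clique problem. The Keller graph $G_{n,s}$ has vertex set
$\{0,\dots,2s-1\}^n$. An edge joins two vertices that disagree in two or more
coordinates, in one of them by exactly $s$. The conjecture holds in dimension
$7$ if and only if $G_{7,64}$ has no clique of size $128$; see~\cite{Cl} for a
formal proof. Debroni et al.~\cite{De} excluded such a clique for $s=2$ by
computer. Kisielewicz and {\L}ysakowska~\cite{K1,KL,K2} reduced the general case
to $s=6$, $4$, and $3$.

Brakensiek, Heule, Mackey, and Narv\'aez~\cite{BHMN} settled these three graphs
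by SAT solving. For $s=6$ they refuted $38\,616$ formulas, with proofs totalling
$224$ gigabytes. Gallicchio, Codel, Avigad, and Heule~\cite{GCAH} recently
improved the encoding and verified the conjecture in Lean, again using a SAT
solver. We know of no earlier proof without a computer search. We give one for
the following statement.

\begin{thm}\label{main}
For every $s\ge1$, the graph $G_{7,s}$ has no clique of size $128$. In
particular, $G_{7,3}$, $G_{7,4}$, and $G_{7,6}$ have none.
\end{thm}

Each point of a tiling defines an oriented graph on the coordinates, with an arc
$i\to j$ if the next cube in direction $i$ is shifted in direction $j$. On seven
coordinates the mean out-degree is at most $3$. We show that a counterexample
exceeds this bound, once missing arcs are accounted for, unless it contains a
five-cube configuration that we call a \emph{pinwheel}. Pinwheels are excluded
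separately: each leads to three pinwheels, and at most two lead to any given
one.

Several ingredients are borrowed. Studying how the neighbours of a cube cover
its facets goes back to Perron. The language of words and covers, and
Lemma~\ref{basic}, come from the theory of polybox codes~\cite{KP,K1,K2}, whose
geometric model originates in~\cite{ABHK}; the parity argument also appears
in~\cite{Fi}. Our links are the siblings of~\cite{K1}. The pinwheel occurs
in~\cite{LS,K2}, and four of its cubes occur in the hardest instance
of~\cite{BHMN}. Our tetrahedron is the non-extensible packing of~\cite{DIP}. The
absence of two-cycles in the oriented graph is familiar from the theory of
classical processes~\cite{BW}. Everything we use is proved below.

The paper is organized as follows. Section~\ref{prelim} fixes the language.
Section~\ref{four} studies covers in dimension four, and Section~\ref{pin} uses
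them to exclude pinwheels. Section~\ref{mean} bounds the mean degree of the
remaining covers. Section~\ref{count} proves Theorem~\ref{main}, and
Section~\ref{concl} concludes.

\section{Preliminaries}\label{prelim}

\paragraph{Words and Tilings.}
The \emph{letters} are the residues modulo $2s$, and $a'=a+s$ is the
\emph{complement} of $a$. Let $X$ consist of all ways to choose one letter from
each complementary pair. We identify a letter with the half of $X$ that chooses
it, and a word of length $n$ with the corresponding box in $X^n$. To \emph{flip}
$a$ is to reverse the choice between $a$ and $a'$.

Two words are disjoint exactly when they are complementary in some position.
Words that meet pairwise have a common point. A \emph{code} is a set of pairwise
disjoint words, and a \emph{tiling} is a code with $2^n$ words. Fixing a point
in some positions of a tiling gives a tiling of the other positions, called a
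\emph{section}. Complementing the $i$th letter of $v$ gives its \emph{twin}
$v^{(i)}$. A clique of size $2^n$ in $G_{n,s}$ is the same as a twin-free
tiling.

We freely permute positions and rename letters in each position, respecting
complements. From now on $*$, $0$, and $1=0'$ are names of letters, with
$*\ne0,1$.

\paragraph{Covers.}
Write $u\sqsubseteq C$ if the word $u$ lies in the union of the code $C$. A
twin-free code $C$ \emph{covers} $u$ if $u\sqsubseteq C$ and $u\notin C$. The
words of $C$ meeting $u$ then form a \emph{cover} of $u$. We usually rename so
that $u=*\cdots*$. A word of the cover \emph{uses} the positions where its
letter is not $*$, and its \emph{degree} $d$ is their number. It occupies the
fraction $2^{-d}$ of $u$. A cover uses the positions that its words use. Two
words are in the same \emph{class} if their letters are equal or complementary
in every position. The parity of the number of complementary positions divides a
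class into even and odd words.

\begin{lem}\label{basic}
Let $u=*\cdots*\sqsubseteq R$, where $R\ne\{u\}$ is a code whose words meet $u$.
\begin{enumerate}
\item[(a)] Fix a position and a letter $e\ne*,*'$. After this position is
deleted, the words that had $e$ there and those that had $e'$ occupy the same
part of $u$.
\item[(b)] A class of maximal degree has as many even words as odd ones. So if
$R$ is twin-free, each word of maximal degree has a \emph{mate} in its class,
complementary to it in an odd number, at least three, of positions.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Flip $e$ at a point of $u$ lying in a word with $e$. The word containing the
new point has $e'$, since otherwise it would contain the old point too.

(b) On $u$, regard the letters other than $*,*'$ as $\pm1$ variables, with
$e'=-e$ and with separate variables for each position. Then
\begin{equation}\label{poly}
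\sum_{v\in R}\ \prod_{i:\,v_i\ne*}\frac{1+v_i}{2}=1.
\end{equation}
Compare the coefficients of the monomial given by the class.
\end{proof}

The lemma also applies to tilings: add a new pair of letters $*,*'$.

\paragraph{Poles and Edges.}
In dimension three, call $0,1$ the \emph{base letters} and $000,111$ the
\emph{poles}. A word disjoint from both poles contains a $0$ and a $1$. It is
therefore a \emph{vertex} of the hexagon $001,101,100,110,010,011$, or an
\emph{edge} such as $c01$, with $c$ not a base letter. This edge meets its two
ends $001$ and $101$. For an edge $g$, let $\bar g$ be obtained by complementing
its non-base letter. Then
\begin{equation}\label{bar}
\text{a word disjoint from $000$, $111$, and $g$ that meets $\bar g$ equals
$\bar g$.}
\end{equation}
So a tiling that contains the poles and $g$ contains $\bar g$.

\paragraph{Pinwheels.}
Up to renaming, a \emph{pinwheel} is the code
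\[
Q=\{000,\ 111,\ *01,\ 1*0,\ 01*\},
\]
possibly followed by a constant word. Its \emph{centre} is $***$, and its
\emph{holes} are $*'01$, $1*'0$, $01*'$. The centre and the holes are the
\emph{corners} of its \emph{tetrahedron}. We need three facts in dimension
three.
\begin{enumerate}
\item[(P1)] The holes are the only words disjoint from $Q$, since $Q$ and its
holes form a tiling and \eqref{bar} applies.
\item[(P2)] The centre and the words of $Q$ are the only words disjoint from all
holes. Indeed, each letter of such a word must separate it from a different
hole, which leaves $3!$ words. Thus $Q$ covers its centre and nothing else.
\item[(P3)] If the union of two pinwheels is a code, they share a word, by size.
If it is also twin-free, they are equal, by (P1).
\end{enumerate}

\begin{lem}\label{three}
A twin-free subset of a three-dimensional tiling is a pinwheel or has at most
four words.
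\end{lem}

\begin{proof}
If no two words are complementary in all positions, the tiling splits into twin
pairs by Lemma~\ref{basic}(b). Otherwise it consists of two poles, $j$ pairs of
edges $g,\bar g$, and $6-2j$ vertices. If $j<3$, the vertices and poles also
split into twin pairs, as one sees on the hexagon. If $j=3$, five words without
twins form a pinwheel.
\end{proof}

\section{Covers in Dimension Four}\label{four}

A word $ge$ of length four has \emph{head} $g$ and \emph{tail} $e$. In a given
cover, $E_e$ is the set of heads with tail $e$. Up to renaming, a cover of
$****$ is called
\begin{itemize}
\item \emph{simple} if it is $Q*$ or $Qa\cup\{***a'\}$;
\item \emph{cyclic} if it is
$\{000*,111*\}\cup\{*01,1*0,01*\}e\cup\{*10,0*1,10*\}e'$;
\item \emph{normal} if it contains $000a$, $111a$, $*01a$, and a word $pa'$ such
that $p$ meets $*'01$.
\end{itemize}

\begin{lem}\label{types}
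\begin{enumerate}
\item[(a)] In any dimension, a cover with all degrees at most $3$ is a pinwheel
or is cyclic on four positions. In particular, every cover in dimension three is
a pinwheel.
\item[(b)] Every cover in dimension four is simple, cyclic, or normal.
\item[(c)] If a cover of $****$ has $E_e=\{g\}$ with $e\ne*$, then $E_{e'}$ is a
pinwheel with centre $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Name two mates $000*\cdots*$ and $111*\cdots*$. No other word begins with a
vertex, as it would be a twin of one of these. None begins with an edge whose
non-base letter is not $*$, as Lemma~\ref{basic}(a) would give its twin. So each
is an edge containing $*$, followed by at most one letter other than $*$. If no
such letter occurs, we have a pinwheel. If an edge is followed by $e$, then
Lemma~\ref{basic}(a) and twin-freeness show that both adjacent edges are
followed by $e'$. Going round the hexagon gives a cyclic cover.

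(b) By (a) we may take mates $000a$ and $111a$ with $a\ne*$. The other members
of $E_a$ are edges. Let $p\in E_{a'}$ meet $000$. Suppose $p$ meets an edge
$g\in E_a$ but lacks its non-base letter. Then $p$ meets $\bar g$, which is
disjoint from $E_a$. By Lemma~\ref{basic}(a), $\bar g$ misses $***$. So $g$
contains $*$, and the cover is normal.

Assume this never happens. As $p\ne000$, it meets a vertex next to $000$, and
hence an edge of $E_a$, say $c01$. Then $p_1=c$, so $p$ meets $100$. Hence some
$1d0$ lies in $E_a$, and $p_2=d$. In the same way some $01e$ lies in $E_a$, and
$p_3=e$. So $p$ is the only word of $E_{a'}$ meeting $000$. It must contain
$000\cap***$, so $p=***$ and the cover is simple.

(c) Inside $***$, each word of $E_{e'}$ lies in $g$. So it has every letter of
$g$ other than $*$. Hence $E_{e'}$ is a cover of $g$.
\end{proof}

A twin-free code $C$ \emph{forces} a word that is not in $C$ but belongs to
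every tiling containing $C$. We use the following rule.
\begin{enumerate}
\item[(F)] Let $C$ contain $000a$, $111a$, $ge$, and $pb'$, where $g$ is an
edge, $p$ meets $\bar g$, and no two of $a,b,e$ are complementary. If $b=e$ or
$p=\bar g$, then $C$ forces $\bar gb$.
\end{enumerate}
Indeed, in any tiling containing $C$, the word through a point of
$\bar g\times(a\cap b\cap e)$ has head $\bar g$ by \eqref{bar}. It is disjoint
from $pb'$, so its tail is $b$. It is not in $C$, being a twin of a word of $C$.

Thus a code containing a cyclic cover forces at least six words. A code
containing a normal cover forces $*'01a$. Apart from $*'01a$, a word disjoint
from $000a,111a,*01a,pa'$ has tail $a'$, or its head is a vertex or edge of the
path
\[
P:\quad 100,\ 110,\ 010,\ 011.
\]

\subsection{Disjoint Covers}

\begin{lem}\label{disjoint}
Let $R,R_1,R_2$ be covers of words $z,z_1,z_2$ in dimension four, with $z_1$
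disjoint from $z_2$. Suppose $R_1\cup R_2$ is a code whose words are disjoint
from all words of $R$. Then $R_1\cap R_2\ne\emptyset$. If $R_1\cup R_2$ is
twin-free, then $z_1$ and $z_2$ are twins.
\end{lem}

\begin{proof}
Write $z_1=wb$, and let $E_e$ refer to $R_1$.

First let $R$ contain a pinwheel $Qa$. A word of $R_1$ whose tail is not $a'$
has a hole of $Q$ as its head. No tail outside $\{a,a',b\}$ occurs, since
Lemma~\ref{basic}(a) would give twins. If $b=a'$, all tails are $a'$. If
$b\ne a'$, a point of $a\cap b$ shows that $w$ lies in the union of the holes,
so $w$ is a hole. As $z_1\notin R_1$, we get $b\ne a$ and $E_a=\{w\}$. In both
cases $E_{a'}$ is a pinwheel with centre $w$. The same holds for $R_2$, and (P3)
gives both claims.

Exchanging roles shows that $R$ contains a pinwheel if $R_1$ or $R_2$ does. So
assume that none of the three does. Each then has at least six words, since a
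normal cover needs two further words for $100$ and $011$. Hence
$R_1\cap R_2\ne\emptyset$.

Let $R$ be normal, with $z=****$. The cover $R_1$ uses position $4$, with some
tails $e,e'$, and we may choose $e\ne a',*'$. Each head in $E_e$ is disjoint
from $000$, $111$, $*01$, and $***$. So it is one of $*'01$, $1*'0$, $*'10$,
$01*'$. Also $|E_e|\ge2$ by Lemma~\ref{types}(c).

Case 1) $e=a$. Then $b\ne a'$, so $w$ is disjoint from $000$, $111$, and $*01$.
As $w$ meets two disjoint words of the list, $w=d10$ for some $d$, and
$E_e=\{1*'0,01*'\}$. By \eqref{bar}, $R$ has a word with head $1*0$, and it has
only one. This head meets $w$, so its tail is $b'$. Thus $R$ determines the last
three letters of $z_1$.

Case 2) $e\ne a$. Then $E_e$ and $E_{e'}$ lie on $P$, so again
$E_e=\{1*'0,01*'\}$. A word of $E_{e'}$ meeting $1*'0$ differs from it, and so
also meets $1*0$. By Lemma~\ref{basic}(a), $w$ misses $1*0$, so $w_2=*'$.
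Likewise $w_3=*'$. Now $w$ meets a pole, so $b=a'$.

The covers $R_1$ and $R_2$ fall under the same case, because $1*'0a$ meets
$1*'0e$. So $z_1$ and $z_2$ agree in the last three positions, and are twins.

Finally let $R$ be cyclic. In a cyclic cover every letter other than $*$ that
occurs in a position occurs there three times. We found $|E_e|=2$ above, so by
exchanging roles neither $R_1$ nor $R_2$ is normal. Both are cyclic, and they
coincide because $|R_1\cup R_2|\le8$. But a cyclic cover determines the word it
covers, whose letters are those that occur without their complements. This
contradicts $z_1\ne z_2$.
\end{proof}

\subsection{Counting Covered Words}

\begin{lem}\label{covered}
Let $C$ be a twin-free subset of a four-dimensional tiling that forces exactly
$f\le4$ words. Let $Z$ be a code of words covered by $C$.
\begin{enumerate}
\item[(a)] If $f=0$, any two words of $Z$ are twins.
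\item[(b)] If $f\ge1$, then $|Z|\le3f$. If equality holds, four words of $Z$
agree in some position, and no two forced words agree in any position.
\item[(c)] If $f\le2$, then $C$ contains at most two pinwheels. If $f\le1$ and
$C$ contains a pinwheel, all covers in $C$ are simple.
\end{enumerate}
\end{lem}

\begin{proof}
Covered words are disjoint from forced words. Once a tail $a$ is chosen, let $A$
and $B$ be the sets of heads with tails $a$ and $a'$. Let $K$ be the set of the
other words of $C$, let $k=|K|$, and let $K_b$ be the set of their heads with
tail $b$.

\medskip\noindent\emph{Case 1) $C$ contains a pinwheel $Qa$, with centre
$\sigma$.}
The heads of $K$ are distinct holes of $Q$. By (F), each $tb\in K$ forces $tb'$,
and each hole $t$ met by $B$ gives the forced word $ta$. Put $q=2$ if $B$ is a
pinwheel and $q=1$ otherwise. Then $|B|\le3+q$ by Lemma~\ref{three}. If $q=2$,
then $B$ and $Q$ share no word, so their sets of holes differ by (P2). By (P1),
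$B$ meets a hole of $Q$, and $Q$ meets a hole $t_0$ of $B$, which forces
$t_0a'$.

A covered word $wb$ can meet $te\in K$ only if $e=b$, since it misses $te'$.
Call it \emph{plain} if it meets no word of $K$. In that case $w\sqsubseteq Q$
unless $b=a'$, and $w\sqsubseteq B$ unless $b=a$. So $w=\sigma$, or $B$ is a
pinwheel with centre $w$. If $wb$ is not plain, then $w\sqsubseteq Q\cup K_b$
and $w\sqsubseteq B\cup K_b$, and $w$ belongs to neither set.

If $B$ meets no hole, then $B\subseteq\{\sigma\}$. So $B\cup K_b$ is twin-free
and too small to cover a word. In this situation, and also when $k=0$ and $q=1$,
every covered word has head $\sigma$ and a simple cover. Outside these two
situations, $B$ meets a hole, $k\le2$, and $f\ge k+q\ge2$. This proves (a) and
the second part of (c), and leaves (b) only for the last situation.

If $k=0$, then $|Z|\le2q<3f$. Let $k\ge1$. For each tail $b$ of $K$, let $W_b$
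consist of the heads of the non-plain words of $Z$ with tail $b$, and the heads
that occur in two plain words of $Z$. This is a code inside the unions of both
$B\cup K_b$ and $Q\cup K_b$. It misses the hole met by $B$, so
$|W_b|\le|B|+|K_b|-1$. Hence
\[
|Z|\le q+\sum_b|W_b|\le q+k(3+q)=3(k+q)-q(2-k)\le3f.
\]

Suppose equality holds. Then $k=2$, the two tails of $K$ differ, and $f=2+q$. At
least seven words of $Z$ are not plain, so four have the same tail. The forced
words have distinct tails. Their heads are the three holes of $Q$, together with
$t_0$ if $q=2$. If $q=2$, then $Z$ and the forced words form a tiling, in which
the heads with tail $a$ are one hole of $Q$ and possibly $\sigma$. By
Lemma~\ref{basic}(a), $t_0$ lies in their union, so $t_0=\sigma$. Thus the heads
are distinct corners of a tetrahedron, and no two agree in any position. This
proves (b).

Now let $f\le2$. A pinwheel other than $Qa$ and $Ba'$ has tails $e,e,e',e',b$
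with $b\ne e,e'$. The heads of its poles are in the same class and differ in
exactly two positions. There are no such heads if $B\subseteq\{\sigma\}$.
Otherwise $k+q\le2$, so $k=q=1$, and the pinwheel contains the word of $K$, say
$01*'b$, and two words of $Qa$. Its constant letter is therefore $0$ in position
$1$ or $1$ in position $2$. Each choice allows at most one pinwheel, by (P3).
The first has an edge $0c*a'$ and the second an edge $d1*a'$, where $c,d$ are
not base letters. These words meet, so at most one choice occurs. This proves
(c).

\medskip\noindent\emph{Case 2) $C$ contains no pinwheel.}
We may assume $Z\ne\emptyset$, and we show $|Z|<3f$. Since $f\le4$, $C$ contains
a normal cover $R$ of $****$, and $*'01a$ is forced. Put $N=\{000,111,*01\}$.
The heads of $K$ lie on $P$. The set $A$ consists of $N$ and at most one edge of
$P$, since two would give twins or a pinwheel. We first make two observations.

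\emph{(i) If $C$ contains $d10e$, with $d10$ an edge and $e\ne a'$, then two
forced words have tail $a'$.}
Here no word of $A$ meets $100$ or $011$, so words of $K$ meet both. In any
tiling containing $C$, the section at a point of $a\cap e$ contains $N$, $*'01$,
$d10$, and $d'10$. Hence it contains $100$ and $011$. Their tails are not $a$,
because of those words of $K$. So they also lie in the section obtained by
flipping $a$, which contains $B$. Regard $100$ and $011$ as poles there. Two
words $g$ of $B$ that meet $000$ and $111$, respectively, are then edges. So the
section contains both words $\bar g$. These meet $A$, so their tails are $a'$.

\emph{(ii) No cover in $C$ of a word $wb$ has a tail $e\notin\{a,a',b\}$.}
Otherwise $E_e$ and $E_{e'}$ lie on $P$, share no word, and occupy the same part
of $w$. So one of them contains an edge. For each edge $g$ in either set, (F)
forces a word with head $\bar g$ and the same tail. Hence $w$ has the non-base
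letter of $g$, and meets both ends of $g$. These ends cannot both be vertices of
the other set, as they would be twins. So the other set has an adjacent edge.
One of the two edges is of the form $d10$. With (i) we have five forced words, a
contradiction.

Now let $wb\in Z$. Its cover uses position $4$. By (ii) and
Lemma~\ref{types}(c), we have $b\ne a,a'$ and
\begin{equation}\label{both}
w\sqsubseteq A\cup K_b,\qquad w\sqsubseteq B\cup K_b,\qquad
w\text{ meets two words of }A.
\end{equation}
Up to symmetry there are three possibilities for $A$.

\emph{$A=N\cup\{d10\}$.} Then $R$ has words $100e_1$ and $011e_2$. As in (i),
every section at a point of $a$ contains $100$ and $011$. So $100e_1'$ and
$011e_2'$ are forced. With (i) this gives $f\ge5$, which is excluded.

\emph{$A=N$.} As $w$ misses $*'01$, \eqref{both} shows that $w_1=*$ and that $w$
meets $*01$ and a pole, say $000$. If $w$ has no base letter, the words of
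$E_{a'}$ miss all vertices of $P$. Those meeting $000$ are then edges $00c$, and
twin-freeness leaves only $00w_3$. Likewise $1w_21\in B$. Applied to $R$, this
gives $00*,1*1\in B$, and hence $w=***$.

Otherwise $w_2=0$. Some $p\in E_{a'}$ then meets $w\cap*01\cap1*'1$. It misses
$1*1$, $100$, and $00*$, which gives in turn $p_2=*'$, $p_3=1$, and $p_1=1$. So
$p$ is a twin of $1*1$, which is impossible. Thus all heads in $Z$ are $***$,
and $|Z|\le2$.

\emph{$A=N\cup\{1d0\}$.} A word of $K$ has head $1d'0$ or begins with $01$.
There is at most one of the first kind, and it forces a word with the same head.
By (ii), $01**\in R$. A second word $01ce$ gives two forced words beginning with
$01$, which leave no room for a third:
\begin{itemize}
\item If $c=*'$, then (F) forces $01*'e'$ and $01**'$.
\item Otherwise $e=*'$, and (F) forces $01*'*$. A section at a point of
$a\cap*'$ contains $A$, $*'01$, $1d'0$, and $01c$, hence also $01c'$. So
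$01c'*'$ is forced.
\end{itemize}
Thus $k\le3$ and $f\ge k$, with $f\ge4$ if $k=3$.

By \eqref{both}, $Z$ has at most $|A|+|K_b|$ words with tail $b$. Equality would
give $000\sqsubseteq B$, so that $B$ would contain $000$ or a pinwheel. Hence
there are at most $3+|K_b|$. If $A\cup K_b$ is twin-free, it must be a pinwheel
with centre $w$. So there are no such words if $K_b=\emptyset$, and at most one
with tail $*$ if $K_*=\{01*\}$. Altogether $|Z|\le4k-3<3f$.
\end{proof}

\section{Excluding Pinwheels}\label{pin}

From now on $V$ is a twin-free tiling of dimension seven. Split the positions
into three and four, and write words accordingly as $cg$. The \emph{fibre}
$C(c)=\{g:cg\in V\}$ is a twin-free code, contained in the section at every
point of $c$. If distinct words $c,d$ meet, each word of $C(c)$ is disjoint from
each word of $C(d)$.

Call $z$ a \emph{site} if $Qz\subseteq V$ for some pinwheel $Q$. If two sites
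meet, their pinwheels share a word by (P3), so the sites are equal, and then so
are the pinwheels. Thus the sites form a code, and each has a centre, three
holes, and a tetrahedron. We record three facts.
\begin{itemize}
\item If $c$ is a hole of $z$, then $C(c)$ covers $z$. Indeed, by (P1) every
word meeting $cz$ begins with $c$, and $cz$ is a twin of a word of $Qz$.
\item A word $h$ forced by $C(c)$ is a site with centre $c$. Indeed, every word
meeting $ch$ ends with $h$, so their first parts cover $c$.
\item A site with centre $c$ is disjoint from all words of $C(c)$.
\end{itemize}
Call a word \emph{shared} if it is a hole of two sites that are not twins.

\begin{lem}\label{holes}
A shared word is the centre of a site, and meets no other hole of any site. No
three distinct holes of sites meet pairwise.
\end{lem}

\begin{proof}
The fibre of a shared word forces a word by Lemma~\ref{covered}(a). Now let
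$c,c_1,c_2$ be pairwise meeting holes of sites $z,z_1,z_2$, where
$c\ne c_1,c_2$ and $z_1\ne z_2$. Lemma~\ref{disjoint} applies to the three
covers. The last two share a word, so $c_1=c_2$. Their union is then twin-free,
so $z_1$ and $z_2$ are twins. This gives the other two claims, since the holes
of a single site are disjoint.
\end{proof}

In a tetrahedron, any two corners are complementary in exactly one position, and
each position holds two different complementary pairs. So if any one corner is
named $\sigma=***$, the others are
\[
\sigma_1(\alpha)=*'\alpha_2\alpha_3',\qquad
\sigma_2(\alpha)=\alpha_1'*'\alpha_3,\qquad
\sigma_3(\alpha)=\alpha_1\alpha_2'*'
\]
for a triple $\alpha$ of letters other than $*,*'$. For
$\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{meet}
\sigma_i(\alpha)\text{ meets }\sigma_j(\beta)\iff\alpha_k\ne\beta_k.
\end{equation}
Together with Lemma~\ref{holes}, this gives:
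\begin{equation}\label{common}
\text{a shared word $\sigma_i(\alpha)$ is a hole of every site with centre
$\sigma$.}
\end{equation}

\begin{lem}\label{tetra}
No tetrahedron has three shared corners.
\end{lem}

\begin{proof}
Let the corners be $\tau_0,\dots,\tau_3$, with $\tau_1,\tau_2,\tau_3$ shared.
Let $H_m$ be the set of sites with centre $\tau_m$. For $m\ne0$ it is nonempty.
By \eqref{common} its members have the other two shared corners as holes, so
they have the given tetrahedron. Then $\tau_0$ is a hole of three sites, which
cannot be pairwise twins. So $\tau_0$ is shared too, and the same statements
hold for $m=0$.

Thus $C(\tau_m)$ covers $Z=\bigcup_{l\ne m}H_l$, and its forced words lie in
$H_m$. Choose $m$ with $|H_m|$ least. Then $|H_m|\le4$ and $|Z|\ge3|H_m|$, so
equality holds in Lemma~\ref{covered}(b). Hence all $H_l$ have the same size,
and the equality case applies to each of them. So no two words of any $H_l$
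agree in a position. Yet four words of $Z$ do, and $Z$ is the union of three
sets $H_l$.
\end{proof}

\begin{lem}\label{two}
Suppose $\sigma$ is the centre of two sites. Then it is the centre of no third,
and every site with hole $\sigma$ has a simple cover in $C(\sigma)$.
\end{lem}

\begin{proof}
Let $h_1,h_2$ be the two sites, and let $z$ be a third site violating the claim.
Every common hole of two of these three sites is shared. Indeed, sites with the
same centre and a common hole have a common edge in their pinwheels, so they are
not twins. And if $z$ has a cover in $C(\sigma)$ that is not simple, this cover
uses every position. Each twin of $z$ then meets $C(\sigma)$, whereas $h_1$ and
$h_2$ do not.

Let $\alpha,\beta,\gamma$ describe the tetrahedra of $h_1,h_2,z$ as seen from
$\sigma$. Lemma~\ref{tetra} gives $\alpha\ne\beta$. For at least two indices
$i$, the word $\sigma_i(\gamma)$ is a hole of $z$. Choose such an $i$ with
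$\alpha_i\ne\beta_i$ if $\alpha,\beta$ differ in at least two entries, and with
$\alpha_i=\beta_i$ otherwise. Then $\sigma_i(\alpha)\ne\sigma_i(\beta)$. By
\eqref{common}, $\sigma_i(\gamma)$ differs from both.

We claim that $\alpha_k=\beta_k=\gamma_k$ for some $k\ne i$. Let $j,k$ be the
indices other than $i$. If $\alpha_i\ne\beta_i$, then $\sigma_j(\alpha)$ meets
$\sigma_k(\beta)$, so $\sigma_i(\gamma)$ does not meet both. Hence
$\gamma_k=\alpha_k$ or $\gamma_j=\beta_j$. Likewise $\gamma_k=\beta_k$ or
$\gamma_j=\alpha_j$. The claim follows, as the three words $\sigma_i$ are
distinct. If instead $\alpha,\beta$ differ only in entry $j$, then
$\sigma_j(\alpha)$ is shared and misses $\sigma_i(\gamma)$. The claim then
follows from \eqref{meet}.

So $\alpha_j,\beta_j,\gamma_j$ are distinct, and we may assume
$\gamma_j\ne\alpha_j'$. Then $\sigma_i(\gamma)$, $\sigma_i(\alpha)$, and
$\sigma_k(\beta)$ meet pairwise, contradicting Lemma~\ref{holes}.
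\end{proof}

\begin{prop}\label{five}
Every cover contained in $V$ uses at least five positions.
\end{prop}

\begin{proof}
A cover using at most four positions lies in a fibre for some split. It is
simple, or the fibre forces a word. Either way $V$ contains a pinwheel. So it
suffices to exclude pinwheels.

Consider the pinwheels of $V$ on all triples of positions. From each pinwheel
$Qz$ draw three arrows, one for each hole $c$. If the cover of $z$ in $C(c)$ is
simple, the arrow goes to the pinwheel in that cover. Otherwise it goes to the
pinwheel at a site forced by $C(c)$, chosen arbitrarily. We show that no
pinwheel receives more than two arrows, which is absurd if there are any.

Fix a target, take its split, and let $\sigma$ be its centre. By
Lemma~\ref{two}, $C(\sigma)$ forces $f\le2$ words.

The source of an arrow of the first kind is constant, and equal to $\sigma$, on
the three positions of the target. So it is a pinwheel in $C(\sigma)$. Its hole
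$c$ can be read off from the target, so it sends only one such arrow there. By
Lemma~\ref{covered}(c), at most two arrows of the first kind arrive.

An arrow of the second kind comes from a site of the same split with hole
$\sigma$, whose cover in $C(\sigma)$ is not simple. If there is one, then $f=1$
by Lemma~\ref{two}. By Lemma~\ref{covered}(c), $C(\sigma)$ then contains no
pinwheel, so no arrow of the first kind arrives. By Lemma~\ref{covered}(b), at
most two of the second kind do, since equality there needs four words.
\end{proof}

\section{The Mean Degree of a Cover}\label{mean}

We will apply Proposition~\ref{five} in the following form.
\begin{enumerate}
\item[(S)] Let the words $u$ and $u_1$ meet. Suppose that all words of $V$
meeting $u\cap u_1$ agree with $u_1$ on a fixed set of at least three positions,
including all those where $u$ and $u_1$ differ. Then $u_1\in V$.
\end{enumerate}
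Otherwise those words would form a cover of $u_1$ using at most four positions.

\subsection{Arcs and Links}

Let $x\in v\in V$. Flipping $v_i$ in position $i$ of $x$ leads to a word
$w\in V$ with $w_i=v_i'$. Draw an \emph{arc} $i\to j$ at $x$ whenever $j\ne i$
and $w_j\ne v_j$. Let $O(i)$ be the set of these $j$. It is nonempty because $V$
is twin-free. The arcs $i\to j$ and $j\to i$ never occur together, as the two
words reached would be distinct and would both contain the doubly flipped point.

If $O(i)=\{j\}$ at some point of $v$, we call $i\to j$ a \emph{link} of $v$,
with \emph{partner} $w$. It is then also a link of $w$, with partner $v$.

\begin{lem}\label{links}
\begin{enumerate}
\item[(a)] If $i\to j$ is a link of $v$, the cover of $v^{(j)}$ uses neither $i$
nor $j$.
\item[(b)] The links of a word involve pairwise disjoint pairs of positions, and
each has only one partner. In particular, $V$ has no three words $000t$, $111t$,
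$gt$ with $g$ an edge.
\item[(c)] At no point do distinct positions satisfy
$O(i),O(j)\subseteq\{i,j,k\}$ and $O(k)\subseteq\{i,j,l\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A word meeting $v^{(j)}$ has $v_j'$, being disjoint from $v$. It then has
$v_i$, being disjoint from the partner.

(b) Two partners for links leaving $i$ would meet or be twins. Two links into
$j$ contradict (a) and Proposition~\ref{five}. Suppose $i\to j$ and $j\to k$ are
links, the second with partner $w$. Then $k\ne i$ by (a). The words meeting
$v^{(j)}\cap w^{(k)}$ agree with $w^{(k)}$ in positions $i,j,k$. So
$w^{(k)}\in V$ by (S), which is impossible. Finally, $gt$ would have two links
into the same position.

(c) We may assume there is no arc $j\to i$. Then $j\to k$ is a link. By (b), no
link leaves $i$, so $i\to k$ is an arc. But then $k\to l$ is a link,
contradicting (b).
\end{proof}

\subsection{Covers Without a Word of Degree One}

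Let $\mu(R)=\sum_{v\in R}2^{-d(v)}d(v)$, where $d(v)$ is the degree of $v$. This
is the mean degree at a random point of the covered word.

\begin{prop}\label{degree}
Let $R\subseteq V$ be a cover that uses at most six positions and has no word of
degree $1$. Then $\mu(R)>3$. If $R$ uses only five positions, then
$\mu(R)\ge25/8$.
\end{prop}

We omit the seventh position from the notation, and take all points inside the
covered word $u=*\cdots*$. If $R$ has $n_d$ words of degree $d$, then
\begin{equation}\label{excess}
64\,(\mu(R)-3)=-16n_2+4n_4+4n_5+3n_6.
\end{equation}
We treat $n_2\le1$ and $n_2\ge2$ separately.

\begin{proof}[Proof for $n_2\le1$]
Call a word \emph{heavy} if its degree is at least $4$. By Lemma~\ref{types}(a),
the maximal degree $m$ is at least $4$. So there are at least two heavy words,
which suffices if $n_2=0$. If $n_2=1$, six heavy words suffice. Assume therefore
that $n_2=1$ and that there are at most five.

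\medskip\noindent\emph{Case 1) $m=4$.}
Take mates $000a**$ and $111a**$. Any other word with $a$ in position $4$ begins
with a vertex or an edge. By twin-freeness and Lemma~\ref{links}(b), it uses
position $5$ or $6$, so it is heavy. Each point of the last two positions lies
in such a word. Otherwise Lemma~\ref{basic}(a) would give a word beginning with
$000a'$, which is a twin of $000a**$. So two of these words are complementary in
position $5$ or $6$.

As $n_4$ is even, they are the only further heavy words. So they are mates, say
$*01ae*$ and $*10ae'*$. Flip $a$ at a point of $000ae*$. By
Lemma~\ref{basic}(a), the word reached misses $100$ and $010$. It is not heavy,
so it is $00*a'**$. Starting from $000ae'*$ we reach $0*0a'**$ instead. These
two words meet, a contradiction.

\medskip\noindent\emph{Case 2) $m\ge5$, and a class of degree $m$ has four
words.}
Let $m=6$. At a point of one of the four words, the six out-degrees sum to at
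most $15$. So two of them are at most $2$. The corresponding flips lead to two
heavy words outside the class, giving six heavy words.

Let $m=5$. The heavy words occupy a multiple of $1/8$ of $u$, so there is no
fifth one. View the four words as $\pm1$ vectors, with $g_1,g_2$ even and
$g_3,g_4$ odd. The monomials of degree $4$ in \eqref{poly} give
$g_1+g_2=g_3+g_4$. So $g_3$ agrees with $g_1$ and $g_2$ wherever they agree. As
$g_3$ differs from each in at least three positions, $m\ge6$, a contradiction.

\medskip\noindent\emph{Case 3) $m\ge5$, and a class of degree $m$ has two
words.}
For each position $i$ where the two mates differ, their monomials omitting
position $i$ have the same sign. So in \eqref{poly} some word outside the class
must contain that monomial. These words are heavy and lie in distinct classes.
Hence there are exactly three, and none has a mate, so each has degree $m-1$.
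Now \eqref{excess} is positive. It remains to exclude the possibility that $R$
uses only five positions.

In that case the heavy words are $000ab$, $111ab$, and three words of degree
$4$. These three have their stars in positions $1$, $2$, $3$, respectively, and
their other letters come from $0,1,a,a',b,b'$. Comparing measures gives $n_3=4$.

Fix a point $y$ of $ab$ in the last two positions. Apart from the mates, the
words over $y$ begin with vertices and edges that fill the hexagon. By
Lemma~\ref{links}(b), none of them is heavy. One of them has $a$, since
otherwise flipping $a$ would lead to a heavy word beginning with $000a'$. Such a
word is an edge containing $*$, followed by $a*$; call it an $a$-edge. Likewise
there is a $b$-edge. There are at most three edges, so we may assume that
$*01*b$ is the only $b$-edge.

By Lemma~\ref{basic}(a), flipping $b$ in the mates leads to words $00*e_1b'$ and
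$1*1e_2b'$, with $e_1,e_2\in\{a,*\}$. If $01*a*\in R$, then $e_1=*$, because
$00*ab'$ would have links $2\to5$ and $5\to3$. Likewise $e_2=*$ if
$1*0a*\in R$. So two $a$-edges would give five words of degree $3$.

Thus there is one $a$-edge, which by symmetry is $*10a*$ or $1*0a*$. Flipping
$a$ in $111ab$ leads to $11*a'e_3$, with $e_3\in\{b,*\}$.
\begin{itemize}
\item For $*10a*$, the two edges and the vertices $100$ and $011$ already give
four words of degree $3$. So $e_1=a$ and $e_3=b$.
\item For $1*0a*$, we have $1*1*b'\in R$, and in the same way $*00a'*\in R$.
Disjointness again gives $e_1=a$ and $e_3=b$.
\end{itemize}
So two heavy words have a star in position $3$, a contradiction.
\end{proof}

\begin{proof}[Proof for $n_2\ge2$]
Take two words of degree $2$. Suppose they use the same positions, say $0c****$
and $1d****$ with $d\ne c$. Then (S) puts the twin $0c'****$ in $V$. So we may
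assume that they are $*01***$ and $1*0***$. Every other word of $R$ then begins
with a vertex or edge of the path $000,010,011,111$. Reversing the path is a
symmetry of this situation.

The word $000***$ is not in $R$, as it would have links $3\to1$ and $1\to2$.
Also, (S) gives the following.
\begin{enumerate}
\item[($\dagger$)] Let $t$ meet $***$. Suppose every word of $R$ meeting $000t$
begins with an edge and has all letters of $t$ other than $*$. Then
$0*0t\in R$.
\end{enumerate}

\medskip\noindent\emph{Step 1: no word $0*0e**$ lies in $R$, and $R$ uses all
six positions.}
The second claim will be reduced to the first. If $0*0e**\in R$, put $b=e'$, and
note that this word has the link $1\to4$. If instead $R$ does not use position
$4$, put $b=*$. In both cases $0*0b**$ is a twin of a word of $R$, and all words
of $R$ meeting it have $b$ in position $4$. By ($\dagger$), $R$ has a word
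$g=000bt$. Choose one of maximal degree.

If $t=**$, then $g=000***$, or $g$ gives $0*0e**$ the link $4\to2$. Both are
impossible. If $t$ has no star, then at a point of $g$ we have
$O(5),O(6)\subseteq\{2,5,6\}$ and $O(2)\subseteq\{3,5,6\}$. This contradicts
Lemma~\ref{links}(c). So we may assume $t=h*$. By maximality and twin-freeness,
all words meeting $000bh'*$ begin with edges. Hence $0*0bh'*\in R$ by
($\dagger$). If $b=e'$, this gives $0*0e**$ the link $4\to5$, which is
impossible. If $b=*$, it contradicts the first claim.

\medskip\noindent\emph{Step 2: no word $01*e**$ with $e\ne*$ lies in $R$.}
Otherwise all words of $R$ meeting $000e**$ begin with $000$. Suppose one of
them uses position $5$ or $6$. Fix position $4$ at a suitable point of $e$, and
apply Lemma~\ref{basic}(b) in the last two positions. It gives two of these
words whose last two letters form twins. They are partners of a link, say
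$5\to4$, and one of them is $g=000bhc$ with $b\ne*$.

If $c\ne*$, take a point of $g$ whose fourth coordinate lies in $e$. There
$O(5),O(6)\subseteq\{4,5,6\}$ and $O(4)\subseteq\{2,5,6\}$, contradicting
Lemma~\ref{links}(c). If $c=*$, the words of $R$ meeting $000b'h*$ have $b'$ and
$h$, by Lemma~\ref{links}(a). None begins with $000$, as it would be a twin of
$g$ or give $g$ the link $4\to6$. By ($\dagger$), $0*0b'h*\in R$, which gives
$g$ the link $4\to2$. This is again impossible.

So all words of $R$ meeting $000e**$ have the form $000b**$, with $b\ne*$.
Twin-freeness gives $b=e$. By symmetry $111e**\in R$ as well, contradicting
Lemma~\ref{links}(b).

\medskip\noindent\emph{Step 3: conclusion.}
Up to symmetry, the remaining candidates for a third word of degree at most $3$
are $0c0***$, $010***$, and $01c***$. The first is a twin of $1*0***$ if $c=*$.
If $c\ne*$, then (S) puts its twin $0c'0***$ in $R$. For the other two, (S)
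gives $000***\in R$. So all words except the first two have degree at least $4$.
They occupy half of $u$, so $\mu(R)\ge3$.

Suppose they all have degree $4$. By ($\dagger$) one begins with $000$, say
$000h**$. Then all words meeting $000h'**$ begin with edges, and ($\dagger$)
contradicts Step~1. Hence $\mu(R)>3$.
\end{proof}

\section{Counting Arcs}\label{count}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the twin-free tiling $V$ exists. Let $v\in V$, and choose a point of $v$
uniformly at random. Let $\mu_i(v)$ be the expected out-degree of $i$. It equals
$\mu(R)$, where $R$ is the cover of $v^{(i)}$ in $V$. Let $\nu_i(v)$ be the
expected number of other positions joined to $i$ by no arc. Each pair of
positions carries at most one arc, so
\begin{equation}\label{total}
\sum_{i=1}^7\Bigl(\mu_i(v)+\tfrac12\nu_i(v)\Bigr)=\binom72=21.
\end{equation}
Call the $i$th summand the \emph{score} of $(v,i)$. Thus the average score is
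$3$.

The cover of $v^{(i)}$ does not use position $i$. It has a word of degree $1$
only if a link of $v$ leaves $i$. So if $i$ belongs to no link of $v$, the score
of $(v,i)$ exceeds $3$ by Proposition~\ref{degree}. Since links are disjoint
pairs and $7$ is odd, such an $i$ exists for every $v$.

By Lemma~\ref{links}(b), the other pairs fall into disjoint quadruples
$(v,i),(v,j),(w,i),(w,j)$, where $v$ and $w$ are the partners of a link
$i\to j$. It suffices to show that each quadruple has total score at least $12$.

Put positions $i,j$ first, and write $v=abz$ and $w=a'cz$. Let $R_1$ and $R_2$
be the covers of $ab'z$ and $a'c'z$. By Lemma~\ref{links}, they use only the
last five positions and have no word of degree $1$. Proposition~\ref{degree}
gives
\[
\Sigma:=\mu(R_1)+\mu(R_2)=\mu_j(v)+\mu_j(w)\ge25/4.
\]
The cover of $v^{(i)}$ consists of $w$ and $R_2$, so $\mu_i(v)=1+\mu(R_2)/2$.
Likewise $\mu_i(w)=1+\mu(R_1)/2$.

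For a point $y\in z$, let $r_1\in R_1$ and $r_2\in R_2$ be the words over $y$.
On average they both use at least $\Sigma-5$ common positions. Let $k$ be one of
these, and let $x$ be a point of $v$ over $y$ with $x_j\in c$. Flipping position
$i$ at $x$ leads to $w$, so there is no arc $i\to k$. Flipping $z_k$ keeps $y$
inside the last five letters of both $r_1$ and $r_2$. So the word reached by
flipping position $k$ begins with two letters disjoint from both $ab'$ and
$a'c'$, and meeting $ab$. These letters are $ab$, so there is no arc $k\to i$
either.

The event $x_j\in c$ has probability $1/2$ and is independent of $y$. Hence
$\nu_i(v)\ge(\Sigma-5)/2$, and the same holds for $\nu_i(w)$. The total score of
the quadruple is therefore at least
\[
\Sigma+\Bigl(2+\frac\Sigma2\Bigr)+\frac{\Sigma-5}2=2\Sigma-\frac12\ge12.
\]
So the average score exceeds $3$, contradicting \eqref{total}.
\end{proof}

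\section{Conclusions and Future Work}\label{concl}

We proved that $G_{7,s}$ has no clique of size $128$, for any $s$. The case
$s=64$ gives Keller's conjecture in dimension $7$ directly, without the
reductions of~\cite{K1,KL,K2}.

The dimension matters in both halves of the proof. A pinwheel leaves only four
other positions, where covers can be described by hand. And the average score in
dimension $n$ is $(n-1)/2$, so that $n=7$ is the last dimension in which it is
at most $3$. It would be interesting to find a shorter proof of
Lemma~\ref{covered}, and to see how far the same counts restrict twin-free
tilings in dimension $8$.

\end{document}
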